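\documentclass[11pt]{article}

\title{Symplectic foliations of the seven-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{theoremA}{Theorem \ref{thm:torus}}
\newtheorem*{theoremB}{Theorem \ref{thm:main}}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\t}{\mathfrak{t}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}\maketitle

\begin{abstract}
We prove that $S^7$ admits a symplectic foliation of codimension one, that is, a regular Poisson structure of corank one. The same holds for every closed, $2$-connected, stably parallelizable $7$-manifold, and in particular for the exotic $7$-spheres. The construction deforms the orbit map of a torus action along the level sets of circle-valued moment maps. It also yields $2$-connected examples in every odd dimension greater than three.
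\end{abstract}

{\let\thefootnote\relax
\footnotetext{\textit{} }
\footnotetext{\textit{2020 Mathematics Subject Classification.} 53D17, 53D20, 57R30, 57R65}
\footnotetext{\textit{Key words and phrases.} symplectic foliations, Poisson structures, split moment maps.}}

\tableofcontents


\section{Introduction}

A \emph{symplectic foliation} on a manifold $M^{2n+1}$ is a cooriented foliation of codimension one, together with a smoothly varying symplectic form on its leaves. It is presented by forms $\alpha\in\Omega^1(M)$ and $\zeta\in\Omega^2(M)$ satisfying
\begin{equation}\label{eq:foliation}
	\alpha\wedge\d\alpha=0,\qquad \alpha\wedge\d\zeta=0,\qquad \alpha\wedge\zeta^n\neq0\ \text{ everywhere}.
\end{equation}
On an oriented manifold this is the same as a Poisson structure of constant rank $2n$.

The underlying formal datum is an almost contact structure. On a closed manifold, every almost contact structure is homotopic to a contact structure \cite{BEM}, and its hyperplane field is homotopic to a foliation \cite{ThurstonFol}. No comparable result is known for symplectic foliations, where the available $h$-principles require openness hypotheses \cite{Bertelson,FF}.

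The traditional test case is that of the odd-dimensional spheres. All of them carry foliations of codimension one, by the work of Reeb, Lawson \cite{Lawson}, Durfee \cite{Durfee}, and Tamura \cite{Tamura}. The Reeb foliation of $S^3$ is symplectic for reasons of dimension. To our knowledge, the only other sphere for which the question has been answered is $S^5$ \cite{Mitsumatsu}.

\begin{theorem*}[Mitsumatsu]
	Lawson's foliation of $S^5$ admits a leafwise symplectic form.
\end{theorem*}

This construction was developed further by Osorno Torres \cite{Osorno} and Mori \cite{Mori}. Kasuya, Kodama, Mitsumatsu, and Mori \cite{KKMM} describe such foliations of $S^5$ as preimages of the Reeb foliation under torus fibrations with Lefschetz singularities, and theirs is the earlier work closest to ours. Gironella and Toussaint \cite{GT} construct symplectic foliations on many simply connected $5$-manifolds. In higher dimensions, the existence results of \cite{BM,GT} provide leaves which are only locally conformally symplectic.

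The compact leaf of Lawson's foliation is the product of a circle with the link of an isolated hypersurface singularity in $\C^3$. The link of such a singularity in $\C^4$ is a simply connected $5$-manifold, whose product with a circle is never symplectic. The direct analogue of Mitsumatsu's construction therefore fails on $S^7$.

Our purpose here is to show that $S^7$ nevertheless admits a symplectic foliation.

Part of the construction can be described in the language of Blacker's work on multisymplectic reduction \cite{Blacker}. There one requires closedness only of a product $\sigma\wedge\eta$, in which $\sigma$ is a $2$-form and $\eta$ is auxiliary, and one studies symmetries through \emph{split moment maps} $\nu\wedge\eta$ and their reduced spaces. For us, $\sigma$ is a symplectic form on the orbits of a torus action and $\eta$ is lifted from a volume form on the orbit space. We keep $\nu$ fixed and change $\eta$, by moving each reduced space separately. The moment map equation then determines the new $\sigma$.

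In Section \ref{sec:fibrations} we define \emph{nodal fibrations} over $3$-manifolds. These have symplectic fibers, but the fiberwise form need not extend to a closed form on the total space. In Section \ref{sec:foliations} we show that, under a mild condition on the monodromy, it does extend to a form which is closed over each leaf of a Reeb foliation. The method of Thurston and Gompf \cite{ThurstonSymp,Gompf} then produces a symplectic foliation.

In Section \ref{sec:actions} we deform orbit maps into nodal fibrations. This gives our first result, in the terminology of Definition \ref{def:simple}.

\begin{theoremA}[Torus actions]
	Suppose that a torus of rank $2m$ acts simply on a closed manifold $Z^{2m+3}$ with orbit space $S^3$, and that the charges span its Lie algebra. Then $Z$ admits a symplectic foliation.
\end{theoremA}

This applies to the moment-angle manifold of any polygon with an odd number of sides. The triangle gives $S^5$, and the pentagon gives $\#_5(S^3\times S^4)$.

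In Section \ref{sec:surgery} we show that certain crossing changes in the link of critical values perform surgeries on the total space. In Section \ref{sec:main} we find that five of these turn the manifold of the pentagon into $S^7$. Further crossing changes realize any even intersection form, and we obtain our main result.

\begin{theoremB}[Symplectic foliations in dimension seven]
	Every closed, $2$-connected, stably parallelizable $7$-manifold admits a symplectic foliation with exactly one compact leaf, which is a $T^4$-bundle over $T^2$. In particular, this holds for $S^7$ with each of its smooth structures.
\end{theoremB}

We do not settle the question for spheres of dimension nine or more. This and other remaining problems are collected in Section \ref{sec:outlook}.

\vspace{.5cm}\noindent
\textbf{Notation and Conventions.} Manifolds, maps, and foliations are $C^\infty$. We write $S^1=\R/\Z$, and we identify an element of the Lie algebra $\t$ of a torus with the vector field that it generates. The standard K\"ahler form on $\C^n$ is $\omega_0$. For a proper map $f$, we denote by $R^q$ the sheaf $R^qf_*\R$, whose stalks are the real cohomology groups of the fibers.


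\section{Nodal fibrations}\label{sec:fibrations}

Let $Y$ be a $3$-manifold and let $m\geq1$.

\begin{definition}\label{def:nodal}
	A \emph{nodal fibration} $(f,\sigma)$ consists of a proper surjection $f:M^{2m+3}\to Y$ with connected fibers, and a nondegenerate alternating form $\sigma_p$ on $\ker\d f_p$ for every $p\in M$, subject to the two conditions below. We say that a $2$-form \emph{extends} $\sigma$ if it restricts to $\sigma_p$ at every point $p$ of its domain.
	\begin{enumerate}[i.]
		\item Every point of $Y$ has a neighborhood $U$ such that $\sigma$ has a closed extension on $f^{-1}(U)$.
		\item The critical values form a cooriented link $L\subset Y$. About each critical point there are coordinates $(s,x,y,z)\in\R\times\C\times\C\times\C^{m-1}$ on $M$, and coordinates in $\R\times\C$ on $Y$ inducing the coorientation of $L=\R\times0$, in which
		\[
			f(s,x,y,z)=(s,xy)
		\]
		and the form $\omega_0$ in the variables $(x,y,z)$ extends $\sigma$.
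	\end{enumerate}
	The fibration has \emph{no invariant cycles} if the monodromy action of $\pi_1(Y\setminus L)$ on the first real homology group of a regular fiber fixes no nonzero vector.
\end{definition}

\begin{remark}
	If $\eta$ is the lift of a volume form on $Y$, then $\sigma\wedge\eta$ is a well-defined closed $5$-form on $M$. On the regular part it is the multisymplectic structure associated to a symplectic fibration in \cite[Section 3]{Blacker}.
\end{remark}

Composing $f$ with a diffeomorphism of $Y$ gives another nodal fibration. We will also need fiber products.

\begin{lemma}\label{lem:product}
	If $(f_k:X_k\to Y,\sigma_k)$, $k=1,2$, are nodal fibrations with disjoint links of critical values, then $(X_1\times_YX_2\to Y,\ \sigma_1\oplus\sigma_2)$ is a nodal fibration.
\end{lemma}

\begin{proof}
	Over each point of $Y$ one of the maps is a submersion, so the fiber product is smooth. Condition i.\ follows by adding closed extensions. Near a regular point of $f_2$, the Darboux theorem with parameters identifies $(f_2,\sigma_2)$ with $(Y\times\C^{m_2}\to Y,\omega_0)$, and likewise for $f_1$. This gives condition ii.
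\end{proof}

Integration of $\sigma$ over cycles defines a class in $H^2$ of each fiber. By condition i., these classes form a section $[\sigma]$ of $R^2$. The next lemma is a relative form of an argument of Thurston \cite{ThurstonSymp}. The cohomology of a compact set is taken to be the direct limit over its neighborhoods.

\begin{lemma}\label{lem:extension}
	Let $K'\subset K\subset Y$ be compact, and let $\zeta'$ be a closed extension of $\sigma$ near $f^{-1}(K')$. Suppose that some $c\in H^2(f^{-1}(K);\R)$ restricts to $[\zeta']$ on $f^{-1}(K')$ and to $[\sigma]$ on each fiber over $K$. Then $\sigma$ has a closed extension near $f^{-1}(K)$ which equals $\zeta'$ near $f^{-1}(K')$.
\end{lemma}

\begin{proof}
	Represent $c$ by a closed form $\zeta_0$ which equals $\zeta'$ over an open neighborhood $U_0$ of $K'$. Cover $K\setminus U_0$ by finitely many open sets $U_j$, $j\geq1$, with closures disjoint from $K'$, over each of which $\sigma$ has an extension of the form $\zeta_0+\d\lambda_j$. This is possible because a local closed extension is cohomologous to $\zeta_0$ on a fiber, and hence near that fiber. Let $(\chi_j)_{j\geq0}$ be a subordinate partition of unity near $K$, put $\lambda_0=0$, and set
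	\[
		\zeta=\zeta_0+\d\sum_j(\chi_j\circ f)\,\lambda_j.
	\]
	Since $\d(\chi_j\circ f)$ vanishes on $\ker\d f$, the restriction of $\zeta$ to $\ker\d f$ is that of $\sum_j(\chi_j\circ f)(\zeta_0+\d\lambda_j)$, which is $\sigma$.
\end{proof}


\section{Symplectic foliations}\label{sec:foliations}

When $H^2(M;\R)=0$ there is no global closed extension of $\sigma$. In this section we construct an extension which is closed along the leaves of a foliation.

\begin{theorem}\label{thm:foliation}
	Let $(f:M\to S^3,\sigma)$ be a nodal fibration with no invariant cycles. Then the preimage under $f$ of a suitable Reeb foliation of $S^3$ is a symplectic foliation of $M$.
\end{theorem}

\begin{proof}
	By Alexander's theorem, the oriented link $L$ is a closed braid \cite[Chapter 2]{Birman}. Thus there are an unknot $A$ disjoint from $L$ and a fibration $\phi:S^3\setminus A\to S^1$ by oriented discs, the \emph{pages}, which are transverse to $L$ and induce its coorientation. Let $V$ be a closed tubular neighborhood of $A$, disjoint from $L$, with coordinates $(a,\rho,\phi)$, where $a\in A$ and $\rho\leq1$ is the radius.

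	\medskip\noindent
	\emph{Step 1: a closed extension over $V$.} On $V\simeq S^1$ the sheaves $R^q$ are locally constant, so they have no cohomology in degrees above one. By the Leray spectral sequence, $[\sigma]$ lifts to $H^2(f^{-1}(V);\R)$. Lemma \ref{lem:extension} gives a closed extension $\zeta'$ near $f^{-1}(V)$.

	\medskip\noindent
	\emph{Step 2: a closed extension over one page.} Let $D$ be the closed disc in which a page meets $S^3\setminus\mathrm{int}\,V$. The map $\pi_1(D\setminus L)\to\pi_1(S^3\setminus L)$ is surjective, by Artin's presentation of the group of a closed braid \cite[Chapter 2]{Birman}. Since $D\cap L$ is finite,
	\[
		H^2(D,\partial D;R^1)\cong H^2_c(\mathrm{int}\,D\setminus L;R^1).
	\]
	By Poincar\'e duality the right-hand side is dual to the space of invariant cycles, and so it vanishes. It follows that $H^2(D;R^1)=0$ and that $H^1(D;R^1)\to H^1(\partial D;R^1)$ is surjective.

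	As $R^0$ is the constant sheaf, the Leray spectral sequence now gives an exact sequence
	\[
		0\longrightarrow H^1(K;R^1)\longrightarrow H^2(f^{-1}(K);\R)\longrightarrow H^0(K;R^2)\longrightarrow0
	\]
	for both $K=D$ and $K=\partial D$. Lift $[\sigma]$ to a class on $f^{-1}(D)$. Over $\partial D$ it differs from $[\zeta']$ by an element of $H^1(\partial D;R^1)$, which we remove by subtracting an element of $H^1(D;R^1)$. By the Mayer--Vietoris sequence, the corrected class and $[\zeta']$ are restrictions of a single class on $f^{-1}(V\cup D)$. Lemma \ref{lem:extension} gives a closed extension $\zeta_D$ near $f^{-1}(V\cup D)$ which equals $\zeta'$ near $f^{-1}(V)$.

	\medskip\noindent
	\emph{Step 3: a leafwise closed extension.} Each $\zeta_D$ is defined over all pages sufficiently close to $D$. Combine finitely many of these forms by a partition of unity in the variable $\phi$. The result is an extension $\zeta\in\Omega^2(M)$ of $\sigma$ which equals $\zeta'$ near $f^{-1}(V)$, and which satisfies $f^*\d\phi\wedge\d\zeta=0$ elsewhere.

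	Define $\alpha_0\in\Omega^1(S^3)$ to be $\d\phi$ outside $V$, and
	\[
		\alpha_0=\chi_1(\rho)\,\d a+\chi_2(\rho)\,\d\rho+\chi_3(\rho)\,\d\phi
	\]
	on $V$. Here the $\chi_j$ are nonnegative; $\chi_1$ is positive exactly for $\rho<\frac12$ and equals $1$ near $0$; $\chi_3$ is positive exactly for $\rho>\frac12$ and equals $1$ near $1$; and $\chi_2$ is a bump function about $\frac12$. Then $\alpha_0$ defines a Reeb foliation transverse to $L$. At a critical point the image of $\d f$ is the tangent line of $L$, so $\alpha=f^*\alpha_0$ is nowhere zero. We have $\alpha\wedge\d\alpha=0$ and $\alpha\wedge\d\zeta=0$.

	\medskip\noindent
	\emph{Step 4: nondegeneracy.} We argue as in \cite{Gompf}. Choose $\beta\in\Omega^2(S^3)$, positive on the pages outside $V$, such that $\alpha_0\wedge\beta$ is a volume form. For $C\geq0$ put $\zeta_C=\zeta+Cf^*\beta$. Then $\alpha\wedge\d\zeta_C=0$, since $\alpha_0\wedge\d\beta$ is a $4$-form on $S^3$.

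	In a chart of Definition \ref{def:nodal} ii., each leaf of $M$ is a graph $s=g(xy)$. It therefore has complex coordinates $(x,y,z)$, in which $f^*\beta$ is a positive multiple of $\ii\,\d(xy)\wedge\d(\overline{xy})$. At the critical point the tangent space of the leaf is $\ker\d f$, on which $\zeta=\omega_0$. Hence $\zeta$ tames the leafwise complex structure on a neighborhood of this point, and on the same neighborhood so does $\zeta_C$ for every $C\geq0$.

	On the compact complement of these neighborhoods $f$ is a submersion, and
	\[
		\alpha\wedge\zeta_C^{m+1}=\alpha\wedge\zeta^{m+1}+(m+1)\,C\,f^*(\alpha_0\wedge\beta)\wedge\zeta^m.
	\]
	The form $f^*(\alpha_0\wedge\beta)\wedge\zeta^m$ is nowhere zero there, because $\sigma$ is nondegenerate. Thus $(\alpha,\zeta_C)$ satisfies \eqref{eq:foliation} for large $C$.
\end{proof}

The leaves are the preimages of the leaves of the Reeb foliation. Exactly one is compact, and it is a fiber bundle over the torus $\{\rho=\frac12\}$.


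\section{Torus actions and split moment maps}\label{sec:actions}

Let $S^1$ act on $\C^2$ by $t\cdot(x,y)=(e^{2\pi\ii t}x,e^{-2\pi\ii t}y)$. The quotient map is
\[
	h=(h_0,h_1)=\big(\pi(|y|^2-|x|^2),\ xy\big):\C^2\longrightarrow\R\times\C,
\]
and the generator $v$ satisfies $\iota_v\omega_0=\d h_0$.

\begin{definition}\label{def:simple}
	An action of a torus $T$ of rank $2m$ on a closed manifold $Z^{2m+3}$ is \emph{simple} if it is free outside finitely many orbits, each of which has a neighborhood $T\times_{S^1}\C^2$ for a circle subgroup $S^1\subset T$ acting as above. The generators $v_j\in\t$ of these circles are the \emph{charges}.
\end{definition}

The orbit space is a $3$-manifold, with $h$ as a chart about each singular orbit. Write $q:Z\to Z/T$ for the orbit map. Choose small open round balls $B_j$ about the origins of these charts, with disjoint closures.

Fix a symplectic form $\sigma_T$ on $\t$ which is integral and unimodular on the lattice of $T$. It defines a symplectic form on each free orbit. By a \emph{splitting} of $T$ we mean a decomposition $T=T_1\times T_2$ into $\sigma_T$-orthogonal subtori with $T_1$ of rank $2$. Every charge is primitive, and so lies in $\t_1$ for some splitting.

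Consider one ball $B=B_j$, with charge $v$. Let $\kappa:q^{-1}(B)\to T/S^1$ be the projection of $T\times_{S^1}\C^2$. Composing $\kappa$ with the character $\sigma_T(v,\cdot\,)$ gives a map
\[
	\nu:q^{-1}(B)\longrightarrow S^1,\qquad \iota_v\sigma_T=\d\nu\ \text{ along the orbits}.
\]
If $\eta$ is the lift of a volume form on $B$, then $\iota_v(\sigma_T\wedge\eta)=\d\nu\wedge\eta$. In other words, $\nu\wedge\eta$ is a circle-valued split moment map in the sense of \cite{Blacker}.

\begin{remark}
	The orbit map is not a nodal fibration, and the Duistermaat--Heckman theorem \cite{DH} shows why. Take $m=1$, and let $S\subset B$ be a small sphere about the origin. A closed extension of $\sigma_T$ to $q^{-1}(S)$ could be made invariant, and the areas of its reduced spaces would then vary linearly in $\nu$, with slope the Chern number $\pm1$. This is incompatible with the periodicity of $\nu$. Our remedy is to send the singular points of different reduced spaces to different points of $B$.
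\end{remark}

\begin{lemma}\label{lem:loop}
	There are an embedding $e:S^1\times\{\tau\in\C:|\tau|<1\}\to B$ and a smooth loop $(\Phi_\nu)_{\nu\in S^1}$ of diffeomorphisms of $B$, supported in a common compact set, such that
	\[
		\Phi_\nu(h_0,h_1)=e(\nu-h_0,\,h_1)
	\]
	for all $\nu$ and all $(h_0,h_1)$ near $0$.
\end{lemma}

\begin{proof}
	Let $e$ be a tubular neighborhood of a circle in $B$. The formula defines a loop of embeddings of a small closed ball in $B$, and we choose $e$ so that they preserve orientation. The space of such embeddings is homotopy equivalent to $SO(3)$. Changing the framing of $e$ by one twist changes the class of the loop in $\pi_1SO(3)=\Z/2$, so we may assume that the loop bounds a disc. By the isotopy extension theorem with parameters \cite{Palais}, this disc of embeddings extends to a disc of compactly supported diffeomorphisms. Its boundary is the required loop.
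\end{proof}

We call $L_j=e(S^1\times0)\subset B_j$ a \emph{ring}, and we call the coordinates $(s,\tau)$ given by $e$ \emph{ring coordinates}. Define $f:Z\to Z/T$ by
\[
	f(p)=\Phi_{\nu(p)}\big(q(p)\big)
\]
over each ball, and by $f=q$ elsewhere. Outside the balls put $\sigma=\sigma_T$. Over $B$, the map $f$ is invariant under the subtorus whose Lie algebra is $v^\perp=\ker\sigma_T(v,\cdot\,)$. Its orbits have codimension one in the fibers, and we define $\sigma$ at regular points by the moment map equations
\begin{equation}\label{eq:moment}
	\iota_\xi\sigma=\sigma_T(\xi,\d\kappa)\big|_{\ker\d f},\qquad\xi\in v^\perp.
\end{equation}
On the singular orbit we have $\ker\d f=(v^\perp/\R v)\oplus\C^2$, and we put $\sigma=\sigma_T\oplus\omega_0$. Near $\partial B$ these definitions return $(q,\sigma_T)$.

\begin{lemma}\label{lem:ring}
	The pair $(f,\sigma)$ is a nodal fibration whose critical values are the rings. The monodromy on $H_1(T;\R)=\t$ about a meridian of $L_j$ in $B_j$ is $\xi\mapsto\xi\pm\sigma_T(v_j,\xi)\,v_j$.
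\end{lemma}

\begin{proof}
	Outside the supports of the loops $\Phi$, closed extensions come from local trivializations of the principal bundle $q$. Over $B$, choose a splitting with $v\in\t_1$, and a lattice basis $v,u$ of $\t_1$ with $\sigma_T(v,u)=1$. Then
	\begin{equation}\label{eq:tube}
		q^{-1}(B)=X\times T_2,\qquad X=S^1\times h^{-1}(B),
	\end{equation}
	where the circle is generated by $u$ and has coordinate $\nu$. The map $f$ factors through $X$. Equation \eqref{eq:moment} says that $\sigma$ is the sum of the constant form on $T_2$ and the form on the fibers of $X\to B$ determined by $\iota_v\sigma=\d\nu$. It therefore suffices to treat $X$.

	The map $(f,\nu):X\to B\times S^1$ is the quotient by the circle generated by $v$. It is a principal bundle away from the fixed set $S^1\times0$, and it sends that set to the curve $\tilde L=\{(e(\nu,0),\nu)\}$. Hence the critical points of $f$ are the fixed points. Each fiber is a torus, with one orbit collapsed if it lies over the ring. At a regular point the plane $\ker\d f$ contains $v$, and $\d\nu$ is nonzero on it, so $\sigma$ is well defined and nondegenerate.

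	Near the fixed set, put $s=\nu-h_0$. Then $(s,x,y)$ are coordinates in which $f=(s,xy)$. On $\ker\d f$ we have $\d\nu=\d h_0=\iota_v\omega_0$, so $\omega_0$ extends $\sigma$. This proves condition ii.\ of Definition \ref{def:nodal}. The vanishing cycle is an orbit of $v$, and the Picard--Lefschetz formula gives the monodromy.

	We obtain condition i.\ by reduction. Let $U$ be a small ball in ring coordinates, centered on the ring. On $f^{-1}(U)$ set $\nu'=\nu-s\circ f$, so that $\nu'=h_0$ near the fixed set. Let $\theta$ be a connection form on the free part. Let $\chi$ be an invariant cutoff function which equals $1$ near the fixed set and is supported where $\nu'=h_0$. The invariant form
	\[
		\zeta_0=\chi\,\omega_0+(1-\chi)\,\theta\wedge\d\nu'
	\]
	satisfies $\iota_v\zeta_0=\d\nu'$, and so it extends $\sigma$. Moreover $\iota_v\d\zeta_0=-\d\iota_v\zeta_0=0$. Thus $\d\zeta_0$ descends to a closed $3$-form on $U\times S^1$ which vanishes near the arc $\tilde L\cap(U\times S^1)$.

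	As $H^3(U\times S^1)=0$, this reduced form equals $\d\beta$ for some $2$-form $\beta$. On a contractible neighborhood of the arc $\beta$ is closed, hence exact, so we may arrange that $\beta$ vanishes near the arc. The lift of $\beta$ annihilates $v$, and therefore vanishes on $\ker\d f$. Consequently $\zeta_0-(f,\nu)^*\beta$ is a closed extension of $\sigma$. For a ball $U$ disjoint from the ring, the same argument applies with $\nu'=\nu$ and $\chi=0$.
\end{proof}

\begin{theorem}[Torus actions]\label{thm:torus}
	Suppose that a torus of rank $2m$ acts simply on a closed manifold $Z^{2m+3}$ with orbit space $S^3$, and that the charges span its Lie algebra. Then $Z$ admits a symplectic foliation.
\end{theorem}

\begin{proof}
	By Lemma \ref{lem:ring}, an invariant cycle of $f$ is $\sigma_T$-orthogonal to every charge, and hence is zero. Apply Theorem \ref{thm:foliation}.
\end{proof}

\begin{example}\label{eg:polygon}
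	Let $\Pi\subset\R^2$ be a convex $k$-gon. Let $\ell_j$, $j\in\Z/k$, be affine functions which are nonnegative on $\Pi$ and define its successive sides. The \emph{moment-angle manifold} of $\Pi$ is the closed $(k+2)$-manifold
	\[
		Z_k=\big\{(a,z)\in\Pi\times\C^k\ :\ |z_j|^2=\ell_j(a)\text{ for all }j\big\}.
	\]
	We have $Z_3\cong S^5$. For $k\geq4$ there is a diffeomorphism \cite{McGavran,BosioMeersseman}
	\begin{equation}\label{eq:mcgavran}
		Z_k\ \cong\ \mathop{\#}_{j=1}^{k-3}\ j\binom{k-2}{j+1}\big(S^{j+2}\times S^{k-j}\big),
	\end{equation}
	where the coefficient is the number of summands.

	Let $T$ be the torus of diagonal matrices in $SU(k)$. It acts freely on $Z_k$ except over the vertices of $\Pi$. Over the vertex $\ell_j=\ell_{j+1}=0$ there is a single orbit, whose stabilizer rotates the normal coordinates $(z_j,z_{j+1})$ with weights $(1,-1)$. The action is therefore simple. Its charges $v_j$ sum to zero, and any $k-1$ of them form a basis of the lattice. The map $(a,z)\mapsto(a,\prod_jz_j)$ identifies the orbit space with $\Pi\times S^1$ with the circles over $\partial\Pi$ collapsed, which is $S^3$.

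	Thus $Z_k$ admits a symplectic foliation whenever $k$ is odd. This gives a closed $2$-connected example in every odd dimension greater than three.
\end{example}


\section{Surgery}\label{sec:surgery}

We keep the notation of Section \ref{sec:actions} and take $m=2$, so that $\dim Z=7$. Fix two charges $v_i,v_j$, and suppose that there is a splitting with $v_i\in\t_1$ and $v_j\in\t_2$. Let $T_{ij}$ be the $2$-torus that they generate. Let $Y_{ij}\subset Z/T$ be the complement of the closures of all the balls other than $B_i$ and $B_j$.

\begin{lemma}\label{lem:split}
	Over $Y_{ij}$, the fibration $(f,\sigma)$ is a fiber product of nodal fibrations $f_1:X_1\to Y_{ij}$ and $f_2:X_2\to Y_{ij}$ with regular fiber $T^2$ and with critical values $L_i$ and $L_j$, respectively. The vector field $v_i$ acts on the first factor and $v_j$ on the second.
\end{lemma}

\begin{proof}
	Outside $B_j$, let $X_1$ be the quotient of $Z$ by the free action of $T_2$. Over $B_i$ this is the space $X$ of \eqref{eq:tube}. Over $B_j$, the same decomposition with the factors exchanged reads $q^{-1}(B_j)=T_1\times X$. There we put $X_1=T_1\times B_j$, and map $Z$ to it by $\mathrm{id}\times f$. The two descriptions agree near $\partial B_j$, where $f=q$. Define $X_2$ symmetrically. By \eqref{eq:tube} and the description of $\sigma$ which follows it, the resulting map $f^{-1}(Y_{ij})\to X_1\times_{Y_{ij}}X_2$ is an isomorphism.
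\end{proof}

We will move one factor relative to the other. The spheres which arise are the familiar matching spheres in fiber products of elliptic surfaces; compare \cite{Schoen,STY}.

\begin{definition}
	Let $I$ be a compact interval and $O\subset\C$ a convex open neighborhood of $[0,1]$. A \emph{band of type $(i,j)$} is an embedding $I\times O\to Y_{ij}$, with coordinates $(s,\tau)$, which meets the rings exactly in $I\times0\subset L_i$ and $I\times1\subset L_j$. We require that, near these two arcs respectively, $(s,\tau)$ and $(s,\tau-1)$ are ring coordinates up to a change $s\mapsto\pm s+\mathrm{const}$. The segments $\{s\}\times[0,1]$ are the \emph{chords} of the band.
\end{definition}

Any embedded arc in $Y_{ij}$ from $L_i$ to $L_j$, with interior disjoint from the rings, can be thickened to a band after an adjustment near its ends.

Fix a band. Lift $\partial_s$ to a circle-invariant vector field on $X_k$ which is the coordinate field near the critical points. Its flow identifies the part of $X_k$ over the band with $I\times E_k$, where $\tau_k:E_k\to O$ is a torus fibration with one node. Near the nodes,
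\[
	\tau_1=x_1y_1,\qquad \tau_2=1+x_2y_2.
\]
Choose circle-invariant discs $\Delta_k\subset E_k$ which consist of one orbit over each point of $[0,1]$, and which are given near the nodes by $y_1=\bar x_1$ and $y_2=-\bar x_2$. Over each chord $\gamma$ we obtain an embedded $3$-sphere
\[
	S_\gamma=\{(p_1,p_2)\in\Delta_1\times\Delta_2:\tau_1(p_1)=\tau_2(p_2)\}\subset Z.
\]
It is the $T_{ij}$-orbit of a path joining the $i$th and $j$th singular orbits.

Let $O'$ be a convex neighborhood of $[0,1]$ with compact closure in $O$. Let $\chi\in C_c^\infty(O)$ equal $1$ near the closure of $O'$. For $w\in O'$, let $G_w$ be the time-one flow on $O$ of $\chi$ times the constant vector field $w-1$. Thus $G_1=\mathrm{id}$, and $G_w(\tau)=\tau-1+w$ near $\tau=1$.

Consider a map $w:I\times[0,1]\to O'$ which equals $1$ near $(\partial I\times[0,1])\cup(I\times0)$. Suppose that it has finitely many zeros, all interior, and that it is an invertible affine map near each of them. We call $w$ \emph{elementary} if it has exactly one zero. Put
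\[
	C_w=\big\{(s,t,p_1,p_2)\in I\times[0,1]\times E_1\times E_2\ :\ \tau_1(p_1)=G_{w(s,t)}(\tau_2(p_2))\big\}.
\]
Where $p_1$ or $p_2$ is a regular point, $C_w$ is smooth and the projection to $(s,t)$ is a submersion. Near the pair of nodes the equation reads
\begin{equation}\label{eq:lefschetz}
	w(s,t)=x_1y_1-x_2y_2.
\end{equation}
Hence $C_w$ is cut out transversely. Its projection to the rectangle has one Lefschetz critical point over each zero of $w$, of either orientation, and is a product outside the support of $\chi$.

Extend $C_w$ by a product to a cobordism from $Z$ to a manifold $Z'$. Over the band, $Z'$ is the fiber product of $f_1$ and $g\circ f_2$, where $g(s,\tau)=(s,G_{w(s,1)}\tau)$. Since $w(s,1)\neq0$, their critical values are disjoint. By Lemma \ref{lem:product}, $Z'$ carries a nodal fibration which agrees with $(f,\sigma)$ outside the band. When $w$ is elementary, its link of critical values differs from that of $f$ by one crossing change.

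\begin{lemma}\label{lem:handle}
	If $w$ is elementary, then the cobordism is obtained by attaching a $4$-handle to $Z$ along $S_\gamma$.
\end{lemma}

\begin{proof}
	A Lefschetz critical point contributes one handle of middle index, attached along its vanishing cycle \cite{Kas}. Here the vanishing cycle is taken along a path from $I\times0$ to the zero of $w$. Our family is pulled back by $w$ from the family $\{\tau_1=G_w(\tau_2)\}$ over $O'$, whose only critical value is $0$. Up to isotopy we may therefore use the segment $0\leq w\leq1$ in $O'$. For $0<w\leq1$, the sets
	\[
		\{(p_1,p_2)\in\Delta_1\times\Delta_2:\tau_1(p_1)=\tau_2(p_2)-1+w\}
	\]
	form a smooth family of embedded spheres in the fibers. For small $w$ this is the standard vanishing cycle $|x_1|^2+|x_2|^2=w$ of \eqref{eq:lefschetz}, and for $w=1$ it is $S_\gamma$.
\end{proof}

We will need several handles on the same band. Divide $I$ into $r+1$ equal intervals $I_0,\ldots,I_r$. A \emph{chain of length $r$} is a map $w$ which is elementary over each $I_a$, and whose restriction over $I_{a-1}\cup I_a$ is symmetric under reflection in the common endpoint. By Lemma \ref{lem:handle}, it attaches $r+1$ handles along parallel copies of $S_\gamma$.

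\begin{lemma}\label{lem:chain}
	If $w$ is a chain of length $r$, then
	\begin{enumerate}[i.]
		\item $C_w$ is stably parallelizable,
		\item $C_w$ contains $4$-spheres $\Sigma_1,\ldots,\Sigma_r$, where $\Sigma_a$ runs algebraically once over the handles $a-1$ and $a$ and over no others, and
		\item $\Sigma_a\cdot\Sigma_b=\pm1$ if $|a-b|=1$, while $\Sigma_a\cdot\Sigma_b=0$ otherwise.
	\end{enumerate}
\end{lemma}

\begin{proof}
	\begin{enumerate}[i.]
		\item The oriented $4$-manifold $E_k$ retracts onto its nodal fiber, which is homotopy equivalent to $S^1\vee S^2$. Its second homology is generated by a regular fiber, a torus with trivial normal bundle. Thus $w_2(E_k)=0$ and $E_k$ is parallelizable. Finally, $C_w$ has trivial normal bundle in $I\times[0,1]\times E_1\times E_2$.
		\item Join the zeros over $I_{a-1}$ and $I_a$ by a horizontal segment. Let $\Sigma_a$ be the union of a Lefschetz thimble over the first half of this segment with its mirror image. The two thimbles represent the cores of the two handles.
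		\item Spheres with $|a-b|>1$ are disjoint. Consecutive spheres meet only at their common critical point. The two segments leave the critical value in opposite directions, so in Morse coordinates the tangent spaces are $\R^4$ and $\ii\R^4$, which are transverse. Over $I_{a-1}\cup I_a$, reflection in $s$ reverses the orientation of $C_w$ and preserves $\Sigma_a$. Hence $\Sigma_a\cdot\Sigma_a=0$.\qedhere
	\end{enumerate}
\end{proof}


\section{Two-connected $7$-manifolds}\label{sec:main}

Let $Z=Z_5$ be the manifold of the pentagon in Example \ref{eg:polygon}. By \eqref{eq:mcgavran},
\[
	Z\cong\#_5(S^3\times S^4)=\partial N,\qquad N=\natural_5(S^3\times D^5).
\]
Homology in this section has integer coefficients, and indices are taken modulo $5$. Define
\[
	\sigma_T(v_i,v_{i+1})=0,\qquad\sigma_T(v_i,v_{i+2})=1.
\]
This is compatible with $\sum_iv_i=0$. The Pfaffian in the basis $v_0,\ldots,v_3$ is $-1$, so $\sigma_T$ is unimodular. The plane spanned by $v_i$ and $v_{i+2}$ is unimodular and orthogonal to $v_{i+1}$. Section \ref{sec:surgery} therefore applies to each pair $(i,i+1)$.

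Choose five disjoint thin bands, one of each type $(i,i+1)$, and let $S_i\subset Z$ be the sphere over a chord of the $i$th band.

\begin{lemma}\label{lem:basis}
	The classes of $S_0,\ldots,S_4$ form a basis of $H_3(Z)\cong H_3(N)\cong\Z^5$.
\end{lemma}

\begin{proof}
	A path from the $i$th to the $(i+1)$st singular orbit sweeps out, under $T_{i,i+1}$, a map from the join $S^1*S^1=S^3$ to $Z$. Since $Z$ is simply connected and the orbits are connected, the homotopy class of this map does not depend on the path. Take the path over the side $\ell_{i+1}=0$ along which every $z_j$ is real and nonnegative. We may then replace $S_i$ by
	\[
		S_i'=\{(a,z)\in Z\ :\ z_{i+1}=0,\ z_{i+3}>0,\ z_{i+4}>0\}.
	\]
	The sides $j$ and $j+2$ of the pentagon are disjoint, so normalizing $(z_j,z_{j+2})$ defines a map $Z\to S^3\subset\C^2$. For $j=i$ it restricts to a bijection on $S_i'$, and so has degree $\pm1$ there. For $j\neq i$, one of $z_j,z_{j+2}$ is real on $S_i'$, so the restriction is not surjective and has degree zero. The matrix of degrees is thus unimodular.
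\end{proof}

We recall two standard results.
\begin{enumerate}[(a)]
	\item A compact $3$-connected $8$-manifold $W$ with nonempty $2$-connected boundary is obtained from $D^8$ by attaching $4$-handles \cite{Smale}. It is determined up to diffeomorphism by its intersection form and the map $H_4(W)\to\pi_3SO(4)$ which records normal bundles \cite{Wall}. An element of $\pi_3SO(4)$ is determined by its Euler and Pontryagin numbers. Thus, when $p_1(W)=0$, the intersection form alone determines $W$.
	\item Every closed, $2$-connected, stably parallelizable $7$-manifold bounds a parallelizable $3$-connected manifold. Indeed, the $J$-homomorphism is surjective in dimension $7$, so some framing is null-bordant, and framed surgery applies to the null-bordism \cite{KM}. The intersection form of such a coboundary is even.
\end{enumerate}

The case of the standard sphere is now immediate. Perform one elementary modification on each of the five bands. By Lemmas \ref{lem:handle} and \ref{lem:basis}, the result bounds a contractible manifold obtained from $N$ by attaching five $4$-handles, and so is $S^7$ by (a). This is the case $r=0$ of the following proof.

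\begin{theorem}[Symplectic foliations in dimension seven]\label{thm:main}
	Every closed, $2$-connected, stably parallelizable $7$-manifold admits a symplectic foliation with exactly one compact leaf, which is a $T^4$-bundle over $T^2$. In particular, this holds for $S^7$ with each of its smooth structures.
\end{theorem}

\begin{proof}
	Write the given manifold as $\partial W_Q$, where $W_Q$ is as in (b) and has even intersection form $Q$ on $\Z^r$. The form may be degenerate.

	\medskip\noindent
	\emph{Step 1: attaching handles.} Place a chain of length $r$ on the band of type $(0,1)$, a chain of length $2r$ on the band of type $(2,3)$, and an elementary modification on each of the other three. Let $W$ be the union of $N$ with the resulting cobordism. By Lemma \ref{lem:basis}, $W$ is $3$-connected. Its boundary is obtained from $Z$ by surgery on $3$-spheres, and so is $2$-connected.

	Orient parallel attaching spheres coherently. Then
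	\[
		H_4(W)=\ker\big(H_4(W,N)\to H_3(N)\big)=\Lambda\oplus\Lambda',
	\]
	where $\Lambda\subset\Z^{r+1}$ and $\Lambda'\subset\Z^{2r+1}$ consist of the combinations of handles in the two chains whose coefficients sum to zero. The spheres of Lemma \ref{lem:chain} are bases of $\Lambda$ and $\Lambda'$. That lemma shows that $p_1(W)=0$ and that both lattices are even. They are orthogonal because the bands are disjoint.

	The matrix of $\Lambda'$ is tridiagonal of size $2r$, with zero diagonal and with entries $\pm1$ beside it. It is therefore unimodular, with an isotropic sublattice of rank $r$. Hence $\Lambda'\cong H^r$, where $H$ is the hyperbolic plane.

	\medskip\noindent
	\emph{Step 2: changing the intersection form.} The elementary modifications are supported over disjoint closed tubes about their chords. Each tube has a middle section lying outside the balls $B_j$, where $f$ is a principal $T$-bundle. An isotopy of $S^3$ supported in this region lifts, by means of a connection, to a $T$-equivariant isotopy of $Z$. The lift preserves the fibration and $\sigma$. We may use it to transport a single elementary modification, together with its framed attaching sphere.

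	In this way, drag the middle section of one tube of the first chain across that of one tube of the second, avoiding all other tubes and ending with disjoint tubes. The two chords cross transversely once, with whichever sign we choose. Over the crossing point, the attaching spheres are orbits of $T_{01}$ and $T_{23}$ in a fiber $T$. Since $v_0,v_1,v_2,v_3$ is a basis of the lattice, these orbits meet transversely in exactly one point. Thus the tracks of the two attaching spheres in $Z\times[0,1]$ have intersection number $\pm1$.

	Moving framed attaching spheres by separate isotopies changes the intersection form on $H_4(W)$ by the intersection numbers of their tracks. By repeating the move, we may therefore add to the pairing between $\Lambda$ and $\Lambda'$ the restriction of any integral pairing on $\Z^{r+1}\times\Z^{2r+1}$. As $\Lambda$ and $\Lambda'$ are direct summands, every integral pairing between them is realized. The forms on $\Lambda$ and $\Lambda'$ themselves are unchanged. Moreover $p_1(W)$ remains zero, because the obstruction to extending a trivialization of $TN$ over a handle depends only on the isotopy class of its framed attaching sphere.

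	\medskip\noindent
	\emph{Step 3: identifying the boundary.} Identify $\Lambda$ with $\Z^r$, and let $Q_0$ be its form. Since $Q_0-Q$ is even, it equals $P+P^{\mathsf T}$ for an integer matrix $P$. The map
	\[
		\psi:\Lambda\longrightarrow\Lambda'\cong H^r,\qquad\psi(x)=(x,Px),
	\]
	satisfies $\psi(x)\cdot\psi(x')=(Q_0-Q)(x,x')$. By Step 2 we may arrange that $x\cdot y=\psi(x)\cdot y$ for all $x\in\Lambda$ and $y\in\Lambda'$. The vectors $x-\psi(x)$ then form an orthogonal complement to $\Lambda'$, and
	\[
		\big(x-\psi(x)\big)\cdot\big(x'-\psi(x')\big)=Q_0(x,x')-\psi(x)\cdot\psi(x')=Q(x,x').
	\]
	So $W$ has intersection form $Q\oplus H^r$. By (a), $W$ is diffeomorphic to the interior connected sum of $W_Q$ with $r$ copies of $S^4\times S^4$. In particular, $\partial W\cong\partial W_Q$.

	\medskip\noindent
	\emph{Step 4: the foliation.} By construction, $\partial W$ carries a nodal fibration over $S^3$, with regular fiber $T^4$, which agrees with $(f,\sigma)$ outside the tubes. The tubes are regular neighborhoods of arcs, so every loop in the complement of the rings can be homotoped off them. The new monodromy group therefore contains that of $f$. By Lemma \ref{lem:ring}, and because the charges span $\t$, there are no invariant cycles. Theorem \ref{thm:foliation} now gives the required foliation.

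	The last assertion holds because homotopy spheres are stably parallelizable \cite{KM}.
\end{proof}

\begin{example}
	The link of an isolated hypersurface singularity in $\C^5$ is $2$-connected and bounds a parallelizable manifold \cite{Milnor}. Every such link, and in particular every Brieskorn $7$-manifold, therefore admits a symplectic foliation.
\end{example}


\section{Outlook}\label{sec:outlook}

We close with three questions which our argument leaves open.

\begin{enumerate}
	\item \textbf{Higher spheres.} Theorems \ref{thm:foliation} and \ref{thm:torus} hold in every odd dimension greater than three. For $m>2$, however, a crossing change modifies a neighborhood of $S^3\times T^{2m-4}$ rather than of a sphere. We do not know how to remove the homology of $Z_k$ in this case, and the question for $S^{2n+1}$ with $n\geq4$ remains open.

	\item \textbf{Pontryagin classes.} The $8$-manifolds of Section \ref{sec:main} are parallelizable. To reach all $2$-connected $7$-manifolds, one would need modifications of nodal fibrations which change $p_1$ in a prescribed way.

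	\item \textbf{Compact leaves.} Each of our foliations has a compact leaf, inherited from the Reeb foliation. We do not know whether $S^7$ admits a symplectic foliation without one.
\end{enumerate}


\end{document}
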